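# 0-Extension and Metric Labeling Are Hard to Approximate Within $\log^{1-\varepsilon}N$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 0-Extension we are given an edge-weighted graph and a metric on some of its vertices, the terminals. Every other vertex must be sent to a terminal so as to minimize the weighted sum of distances across edges. Metric Labeling adds assignment costs. Both problems have $O(\log N)$-approximations on instances of size $N$. For two decades the best hardness factors in terms of $N$ have been $\log^{1/4-\varepsilon}N$ for 0-Extension [Karloff–Khot–Mehta–Rabani] and $\log^{1/2-\varepsilon}N$ for Metric Labeling [Chuzhoy–Naor]. We prove that both problems are hard to approximate within $\log^{1-\varepsilon}N$, unless NP has randomized quasi-polynomial time algorithms. The exponent is optimal. The reduction starts from gap 3-coloring and does not use unique games. Its analysis combines an inequality for mostly locally constant maps on a high-dimensional torus with a rigidity theorem for towers of random lifts.

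## 1 Introduction

An instance of **0-Extension** consists of a graph $(V,E)$ with weights $w_e\ge 0$, a set $T\subseteq V$ of $k$ terminals, and a metric $D$ on $T$. A solution is a map $f:V\to T$ fixing every terminal, and its cost is
$$\sum_{uv\in E}w_{uv}\,D(f(u),f(v)).$$
In **Metric Labeling**, $T$ is an abstract set of $k$ labels, and one also pays a given cost for assigning each label to each vertex. It contains 0-Extension as a special case. We write $N=|V\cup T|$.

0-Extension has an $O(\log k/\log\log k)$-approximation [FHRT03], improving on [CKR05]. Metric Labeling has an $O(\log k)$-approximation [KT02, FRT04].

Two kinds of lower bounds are known. The first kind is integrality gaps. Schwartz and Tur [ST21] proved a gap of $\Omega(\log^{2/3}k)$ for the metric relaxation of 0-Extension. Chen and Zhu [CZ26] recently obtained $\Omega(\log^{1-\varepsilon}k)$ for the stronger earthmover relaxation. By [MNRS08], the latter gives unique games hardness when $k$ is a *fixed constant*. It does not give a factor that grows with the instance.

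The second kind does grow with the instance, but is far from the upper bounds. Assuming $\mathrm{NP}\not\subseteq\mathrm{DTIME}(n^{\mathrm{polylog}\,n})$, Metric Labeling is hard within $\log^{1/2-\varepsilon}N$ [CN07] and 0-Extension is hard within $\log^{1/4-\varepsilon}N$ [KKMR09]. Thus an $O(\sqrt{\log N})$-approximation had not been ruled out for either problem.

### 1.1 Our Result

We determine the exponent for both problems.

**Theorem 1.1.** *For every $\varepsilon>0$, neither 0-Extension nor Metric Labeling has a polynomial-time $\log^{1-\varepsilon}N$-approximation, unless $\mathrm{NP}\subseteq\mathrm{ZPTIME}(n^{\mathrm{polylog}\,n})$.*

Our reduction is randomized, so the assumption is slightly stronger than that of [CN07, KKMR09]. A stronger assumption gives a sharper bound.

**Theorem 1.2.** *Metric Labeling has no polynomial-time $\log N/(\log\log N)^7$-approximation, unless $\mathrm{NP}\subseteq\mathrm{ZPTIME}(2^{n^\delta})$ for every $\delta>0$.*

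### 1.2 Our Approach

Chuzhoy and Naor combine $M$ copies of a hard constraint problem into an instance of size $n^{O(M)}$, and obtain a gap of order $\sqrt M$. We need a gap of nearly $M$ at about the same size.

Each of our $M$ coordinates holds an edge of the graph to be colored, together with a position on a circle. A label colors the $M$ edges. A typical step moves every position by a tiny amount, about $\phi$. The color of a vertex can be changed only by carrying the position between two distant arcs.

We keep only a sparse random set of steps. As a result, long paths advance at Euclidean speed about $\phi$, even though a single step has Euclidean length $\phi\sqrt M$. Changing $b$ colors therefore costs about $\sqrt b/\phi$, whereas a proper coloring pays $1$ per step.

Without a proper coloring, colors must change. Changing them one at a time happens at rate $\phi M$ and costs $1/\phi$ each time. Changing them all together, as in Raz's counterexample to strong parallel repetition [R11, KORW08], happens at rate $\phi\sqrt M$ and costs $\sqrt M/\phi$ each time. Both strategies pay $M$ per step. We prove that no strategy does much better.

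### 1.3 Proof Overview

The proof has two parts. The first is analytic. Consider a map $F$ from the $M$-dimensional torus to $[0,1]^M$ that is locally constant at most points, and whose average Euclidean change per step is much less than $\phi M$. We show that a typical coordinate $F_a$ hardly depends on the $a$-th position. A nearly proper coloring can then be read off. This already settles Metric Labeling.

0-Extension has no assignment costs, so a vertex may take a label meant for a distant vertex. The second part prevents this by placing the instance in a tower of random lifts, with edge lengths decreasing from level to level. A cheap map that moves many points far at one level, but few at the preceding level, would give an approximate section of a random lift. An argument with fundamental groups shows that there is no such section.

### 1.4 Related Work

Taking as the metric the path distance in a graph of consistent labels, in which changing a value requires two kinds of moves, is due to Chuzhoy and Naor [CN07]. Random extensions at several length scales, and the topological obstruction to their sections, are due to Schwartz and Tur [ST21], who also proposed iterating the construction. Chen and Zhu [CZ26] analyzed such towers using the local sparsity of random graphs (see also [CMM10]), which we use as well. In those two works every integral solution is expensive. Here the identity map of the tower must be cheap, and the task is to show that all cheap maps stay near it.

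The last step of our analytic lemma is an elementary substitute, with a logarithmic loss, for Stein's dimension-free bounds on Riesz transforms [S83]. A proof of the unique games conjecture has been announced [O26], but we do not use it.

**Paper Organization.** Section 2 lists the results we cite. Section 3 builds the instance, and Section 4 treats colorable inputs. Section 5 proves the rigidity theorem and deduces the main results from it and from Theorem 5.3. Section 6 proves Theorem 5.3.

## 2 Preliminaries

Logarithms are natural, and $\|\cdot\|$ denotes the Euclidean or Frobenius norm. Graphs may have parallel edges but have no loops. We write $\mathrm{hop}$ for unweighted graph distance and $\square$ for the Cartesian product. The abbreviation w.h.p. means with probability $1-o(1)$ as $n\to\infty$, and $n$ is always assumed large.

**Fact 2.1 ([P94]).** *There is a constant $\eta_0>0$ for which it is NP-hard to distinguish 3-colorable graphs from graphs in which every 3-coloring leaves at least an $\eta_0$ fraction of the edges monochromatic.*

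We call graphs of the second kind *NO instances*.

**Fact 2.2 ([LU95]).** *For every prime $\Delta$ and odd $\kappa\ge3$ there is an explicit $\Delta$-regular graph with $2\Delta^\kappa$ vertices and girth at least $\kappa+5$.*

The *random $m$-lift* of a graph $H$ has vertex set $V(H)\times[m]$. For each edge $uv$ of $H$ it contains an independent uniformly random perfect matching between $\{u\}\times[m]$ and $\{v\}\times[m]$.

## 3 The Hard Instance

Let $\Gamma$ be a simple graph on $n$ vertices, none of them isolated. Let $M$ be a multiple of $10$ with $\log^6n\le M\le n$. Put
$$\phi=M^{-2},\qquad L=M^3,$$
and fix a prime $\Delta\in[M^{15},2M^{15}]$. On the circle $\mathbb T=\mathbb R/\mathbb Z$ mark the arcs $A_0=[0,0.1)$ and $A_1=[0.5,0.6)$.

**Definition 3.1.** A *state* is a sequence $q=((u_a,v_a),x_a)_{a\in[M]}$. Here $(u_a,v_a)$ is a directed edge of $\Gamma$ with *tail* $u_a$ and *head* $v_a$, and the *position* $x_a\in\mathbb T$ is a multiple of $\phi$. Let $\Omega$ be the set of states. A *random move* from $q$ does one of the following, each with probability $1/2$.

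1. *Slide.* Add $\phi\lfloor U_a+\xi_a\rfloor$ to every $x_a$. The $U_a$ are uniform in $[0,1)$, the $\xi_a$ are standard Gaussians, and all are independent.
2. Choose $a\in[M]$ uniformly. If $x_a\in A_0$, *pivot*: replace $v_a$ by a uniformly random neighbor of $u_a$. If $x_a\in A_1$, *reverse*: exchange $u_a$ and $v_a$. Otherwise do nothing.

If $q$ is uniform and $q'$ is a random move from $q$, then $(q,q')$ and $(q',q)$ have the same law. Let $\mathcal D$ be this law conditioned on $q\ne q'$, an event of probability at least $1/3$.

**Definition 3.2.** The graph $Q$ has vertex set $\Omega$ and $\Delta|\Omega|$ edges, drawn independently from $\mathcal D$.

A *label* consists of a state together with, separately for each coordinate $a$, distinct colors in $\{1,2,3\}$ for $u_a$ and $v_a$. Let $\Sigma$ be the set of labels. Two labels are *adjacent* if their states are adjacent in $Q$ and, in each coordinate, they agree on the vertices common to their two edges. Let $\tilde d$ be the minimum of $L$ and the hop distance in this graph on $\Sigma$.

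For 0-Extension, fix an integer constant $t\ge4$ and specialize to
$$\rho=10\lceil\log^6n\rceil,\qquad M=\rho^t,\qquad r=3t,\qquad \ell_j=L/\rho^j\quad(0\le j\le r).$$
Thus $\ell_r=1$. By Fact 2.2 there is a $\Delta$-regular graph $G$ of girth greater than $4M$ with $\log|V(G)|=O(M\log M)$.

**Definition 3.3.** Let $B_0=\dots=B_{r-1}=G$ and $B_r=Q$. Let $Z_0=G$, with all edges of *level* $0$. For $1\le j\le r$, let $Z_j$ be the random $m_j$-lift of $B_j\square Z_{j-1}$, where
$$m_j=|V(B_j\square Z_{j-1})|^{20}\,M^{100\rho M}.$$
Edges lying over edges of $B_j$ have level $j$. The other edges inherit their levels from $Z_{j-1}$. Edges of level $i$ have length $\ell_i$, and $d_j$ is the minimum of $M^4$ and the resulting path distance in $Z_j$.

Write $E_i(Z_j)$ for the set of edges of level $i$. Write $b_j:Z_j\to B_j$ and $\pi_j:Z_j\to Z_{j-1}$ for the projections, where $b_0$ is the identity. The map $\pi_j$ does not increase distances. For $i<r$ the edges of level $i$ form a covering graph of $G$, which in particular is $\Delta$-regular.

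The 0-Extension instance $\mathcal I$ is defined as follows.

* The non-terminals are the vertices of $Z_r$.
* The terminals are the pairs $(z,\sigma)$, where $z\in V(Z_r)$ and $\sigma$ is a label with state $b_r(z)$. The metric is
$$D((z,\sigma),(z',\sigma'))=d_r(z,z')+\tilde d(\sigma,\sigma').$$
* Every edge of $E_i(Z_r)$ is present, with weight $1/(\ell_i|E_i(Z_r)|)$.
* Every non-terminal $z$ is joined to one arbitrary terminal of the form $(z,\sigma)$, with weight $1/(L|V(Z_r)|)$.

Since $\log|\Sigma|=O(M\log n)$ and $r$ is constant, the size of $\mathcal I$ satisfies
$$\log N=O_t(\rho M\log M)\le\rho^{t+2}\le M^2. \tag{1}$$
The instance can be sampled in time polynomial in $N$, up to $o(1)$ error in total variation.

## 4 The Intended Solution

**Lemma 4.1.** *If $\Gamma$ is 3-colorable then, for every outcome of the random choices, $\mathcal I$ has a solution of cost at most $r+3$.*

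*Proof.* A proper coloring gives a label $\sigma(q)$ for each state $q$, and adjacent states get adjacent labels. Send $z$ to $(z,\sigma(b_r(z)))$. An edge of level $i<r$ keeps the state, so it spans distance at most $\ell_i$. An edge of level $r$ spans distance at most $2$. An edge to a terminal spans distance at most $L$. Summing with the weights gives the claim. ∎

## 5 Rigidity and the Analysis of Arbitrary Solutions

Our goal is the following lemma.

**Lemma 5.1.** *If $\Gamma$ is a NO instance then w.h.p. every solution of $\mathcal I$ costs more than $M/\rho^2$.*

**Definition 5.1.** For $f:V(Z_j)\to V(Z_j)$ let
$$c_j(f)=\frac1L\,\mathbb E_z\,d_j(z,f(z))+\sum_{i\le j}\frac1{\ell_i}\,\mathbb E_{zz'\in E_i(Z_j)}\,d_j(f(z),f(z')).$$
Call $z$ *far* if $\mathrm{hop}_{B_j}(b_j(z),b_j(f(z)))>M$. Let $\mathrm{far}_j(f)$ be the fraction of far vertices.

For $g:\Omega\to\Sigma$, call $q$ *far* if the state of $g(q)$ is more than $M$ hops from $q$ in $Q$. Let $\mathrm{far}(g)$ be the fraction of far states, and let
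$$\mathrm{len}(g)=\mathbb E_{qq'\in E(Q)}\,\tilde d(g(q),g(q')).$$

**Theorem 5.2.** *W.h.p., for all $j\le r$ and all $f:V(Z_j)\to V(Z_j)$,*
$$\mathrm{far}_j(f)\le7^j\Big(\frac{\rho\,c_j(f)}M+\frac1\rho\Big).$$

**Theorem 5.3.** *Let $\Gamma$ be a NO instance, and let $M$ be any multiple of $10$ in $[\log^6n,n]$. W.h.p. every $g:\Omega\to\Sigma$ satisfies*
$$\mathrm{far}(g)+\mathrm{len}(g)/M\ge\log^{-5}n.$$

The next lemma lets us replace each fiber of a lift by one random representative.

**Lemma 5.4.** *Let $H$ be a graph with $|E(H)|\ge M^{14}|V(H)|$, and let $\hat H$ be its random $m$-lift. Let $S$ be a set with $\log|S|\le M^2$, and let $\psi:S^2\to[0,1]$ be symmetric. With probability at least $1-2e^{-m}$, every $f:V(\hat H)\to S$ satisfies*
$$\Big|\mathbb E_{xy\in E(\hat H)}\psi(f(x),f(y))-\mathbb E_h\,\mathbb E_{uv\in E(H)}\psi(f(u,h_u),f(v,h_v))\Big|\le M^{-5},$$
*where the $h_u\in[m]$ are independent and uniform.*

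*Proof.* Fix $f$. The second term is the expectation of the first over the lift. Expose the $m|E(H)|$ matching edges one at a time. Exchanging two partners in a matching changes the sum of the $\psi$-values by at most $2$, so the Doob martingale of this sum has differences at most $2$. By Azuma's inequality the failure probability is at most $2\exp(-M^{-10}m|E(H)|/8)$. Take a union bound over the at most $\exp(M^2m|V(H)|)$ maps $f$. ∎

*Proof of Lemma 5.1.* Assume the conclusions of Theorems 5.2 and 5.3. Assume also the conclusion of Lemma 5.4 for the edges of level $r$, with $S=\Sigma$ and $\psi=\tilde d/L$.

Suppose that a solution $z\mapsto(f(z),\sigma(z))$ has cost $c\le M/\rho^2$. Then $c_r(f)\le c$, so $\mathrm{far}_r(f)\le2\cdot7^r/\rho$. Moreover, the average of $\tilde d(\sigma(z),\sigma(z'))$ over edges of level $r$ is at most $c$.

Choose $y\in V(Z_{r-1})$ and indices $h_q\in[m_r]$ independently and uniformly, and put $g(q)=\sigma(q,y,h_q)$. Then $\mathbb E\,\mathrm{far}(g)=\mathrm{far}_r(f)$ and $\mathbb E\,\mathrm{len}(g)\le c+1$. Hence some $g$ has $\mathrm{far}(g)+\mathrm{len}(g)/M=O_t(1/\rho)$. This contradicts Theorem 5.3. ∎

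*Proof of Theorem 1.1.* Lemmas 4.1 and 5.1 give a gap of $\rho^{t-2}/(r+3)>\rho^{t-3}$. By (1), this exceeds $\log^{1-\varepsilon}N$ once $t-3\ge(1-\varepsilon)(t+2)$. The size $N$ is quasi-polynomial in $n$.

An approximation algorithm would therefore decide SAT in randomized quasi-polynomial time, and would never reject a satisfiable formula. Acceptance can be certified by finding a satisfying assignment through self-reducibility, so we obtain a zero-error algorithm. The claim for Metric Labeling follows because it contains 0-Extension. ∎

*Proof of Theorem 1.2.* Take $M=10\lceil n^\delta\rceil$ for a small constant $\delta>0$. Use the graph $Q$ with edge weights $1/|E(Q)|$ and the label metric $(\Sigma,\tilde d)$. Assigning a label to $q$ costs $0$ if the label has state $q$, and costs $L$ otherwise.

If $\Gamma$ is 3-colorable, the optimum is at most $1$. If $\Gamma$ is a NO instance, Theorem 5.3 shows that w.h.p. the optimum is at least $M/\log^5n$. Since $M\le\log N=O(M\log n)$, this gap exceeds $\log N/(\log\log N)^7$. The running time is $2^{O(n^\delta\log n)}$, and $\delta$ is arbitrary. ∎

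The rest of this section proves Theorem 5.2. Every vertex of $Q$ has expected degree at most $6\Delta$. By a Chernoff bound, w.h.p.
$$Q\text{ has maximum degree at most }12\Delta. \tag{2}$$
Fix such a $Q$. Then all graphs in the tower have maximum degree at most $M^{16}$.

**Lemma 5.5.** *W.h.p., for all $1\le j\le r$, every connected subgraph of $Z_j$ on $w\le m_j^{0.1}$ vertices has at most $(1+\frac1{\rho M})w$ edges.*

*Proof.* Write $m=m_j$. Describe a connected subgraph with $w$ vertices and $w+i$ edges, where $i\ge1$, by the following data:

* a root, for which there are at most $m^{1.05}$ choices;
* the shape of a spanning tree and the base edge under each tree edge, at most $(4M^{16})^w$ choices;
* one endpoint in the tree and a base edge for each of the $i+1$ remaining edges, at most $(wM^{16})^{i+1}$ choices.

Expose the tree edges and then the remaining edges. Each remaining edge must be new and must end at one of the $w$ tree vertices. This has conditional probability at most $w/(m-w)\le2w/m$. Since $2w^2M^{16}/m\le m^{-0.75}$, such a subgraph exists with probability at most
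$$m^{1.05}M^{17w}m^{-0.75(i+1)}\le M^{17w}m^{-0.45i}.$$
If $i>w/(\rho M)$ then $m^{0.2i}\ge M^{20w}$, so the bound is at most $M^{-3w}m^{-i/4}$. The sum over $w$ and $i$ is $o(1)$. ∎

The following lemma plays the role of the no-split theorem of [ST21].

**Lemma 5.6.** *Assume the conclusion of Lemma 5.5, and let $s:V(Z_{j-1})\to V(Z_j)$ be any map. The fraction of edges $zz'\in E_{j-1}(Z_{j-1})$ with $\mathrm{hop}_{Z_j}(s(z),s(z'))\le M$ is at most*
$$2\,\mathrm{far}_{j-1}(\pi_j\circ s)+2/\rho.$$

*Proof.* Let $E'$ consist of those edges in the statement that have no far endpoint with respect to $\pi_j\circ s$. By regularity, it suffices to show that $E'$ is at most a $2/\rho$ fraction of $E_{j-1}(Z_{j-1})$.

For $e=zz'\in E'$ choose a path $P_e$ from $s(z)$ to $s(z')$ with at most $M$ edges. The union $J$ of these paths has at most $m_j^{0.1}$ vertices. Weight each edge of $J$ by the number of paths using it. The total weight is at most $M|E'|$.

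Scan the edges of $J$ in order of decreasing weight. Keep an edge if every component of the kept graph still has at most one cycle. This is the greedy algorithm for the bicircular matroid, in which a connected graph on $w$ vertices that is not a tree has rank $w$. By Lemma 5.5, at most a $1/(\rho M)$ fraction of each prefix of the order is discarded. Summation by parts shows that the discarded weight is at most $|E'|/\rho$. Let $J'$ be the kept graph, and let $E''=\{e\in E':P_e\subseteq J'\}$. Then $|E'\setminus E''|\le|E'|/\rho$.

Let $Y$ be a component of the graph formed by $E''$, viewed as a 1-complex. The map $p=b_{j-1}:Y\to G$ is the restriction of a covering map to a subgraph, so it is injective on fundamental groups. Let $S:Y\to J'$ send each edge $e$ along $P_e$, and let $p'=b_{j-1}\circ\pi_j$.

For each vertex $z$ of $Y$, join $p(z)$ to $p'(S(z))$ by a path in $G$ with at most $M$ edges. This is possible because $z$ is not far. For an edge $e$ of $Y$, the two paths at its endpoints, together with $p(e)$ and $p'(P_e)$, form a closed walk with at most $3M+1$ edges. By the girth of $G$ this walk is contractible. Hence $p$ is homotopic to $p'\circ S$, and so $S$ is injective on fundamental groups.

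Every component of $J'$ has a cyclic fundamental group, so $Y$ has at most one cycle. Therefore
$$|E''|\le|V(Z_{j-1})|=\frac2\Delta|E_{j-1}(Z_{j-1})|.$$
Since $2/\Delta\le1/\rho$, the lemma follows. ∎

*Proof of Theorem 5.2.* Let $j\ge1$ and $b\in V(B_j)$. Call two vertices of $Z_j$ *$b$-linked* if they are joined by a path with at most $M$ edges that has no vertex in $b_j^{-1}(b)$. The subgraph induced on $b_j^{-1}(b)$ is a random lift of $Z_{j-1}$, and the relation of being $b$-linked is independent of this lift.

For every $j$, every $b$ and every $i<j$, apply Lemma 5.4 to the edges of level $i$ in this lift. Take $S=V(Z_j)$ and each of the two functions
$$\psi_1(y,y')=M^{-4}d_{j-1}(\pi_j(y),\pi_j(y')),\qquad\psi_2(y,y')=\mathbf 1[y,y'\text{ are }b\text{-linked}].$$
W.h.p. all these applications succeed and Lemma 5.5 holds. We assume so and use induction on $j$.

For $j=0$, a far vertex has $d_0(z,f(z))=ML$. Hence $\mathrm{far}_0(f)\le c_0(f)/M$.

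Let $j\ge1$ and $c=c_j(f)$. By Markov's inequality, all but a $\rho c/M$ fraction of the edges $zz'$ of level $j-1$ satisfy $d_j(f(z),f(z'))\le M\ell_j$. For such an edge the two images are joined by a path with at most $M$ edges. If $z$ is far, this path cannot reach $b_j^{-1}(b_j(z))$. So at least a fraction $\mathrm{far}_j(f)-\rho c/M$ of the edges of level $j-1$ have $b_j(z)$-linked images.

Choose $b\in V(B_j)$ and indices $h_y\in[m_j]$ independently and uniformly. Put $s(y)=f(b,y,h_y)$ for $y\in V(Z_{j-1})$. The estimate for $\psi_1$ gives
$$\mathbb E\,c_{j-1}(\pi_j\circ s)\le c+r/M\le c+1.$$
The estimate for $\psi_2$ and Lemma 5.6 give
$$\mathrm{far}_j(f)-\frac{\rho c}M-M^{-5}\le2\,\mathbb E\,\mathrm{far}_{j-1}(\pi_j\circ s)+\frac2\rho.$$
Apply the induction hypothesis and use $\rho/M\le1/\rho$. This yields
$$\mathrm{far}_j(f)\le(4\cdot7^{j-1}+3)\Big(\frac{\rho c}M+\frac1\rho\Big),$$
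which completes the induction. ∎

## 6 Locally Constant Maps and the Proof of Theorem 5.3

The tower plays no role in this section. The letter $C$ denotes absolute constants, which may change from line to line.

### 6.1 An Inequality on the Torus

Let $X$ be uniform in $\mathbb T^M$, let $\xi$ be an independent standard Gaussian vector, and let $X'=X+\phi\xi$. Write $E_a$ for averaging over the $a$-th variable.

**Lemma 6.1.** *Let $F:\mathbb T^M\to[0,1]^M$ be measurable with finitely many values. Put*
$$\tau=\Pr[F(X)\ne F(X')],\qquad\gamma=\frac{\mathbb E\|F(X)-F(X')\|}{\phi M}.$$
*Then*
$$\frac1M\sum_a\int(F_a-E_aF_a)^2\le10\tau+C\big(\sqrt\gamma+M^{-1/2}\big)\log^{3/2}M.$$

The term $\tau$ is needed. A fine discretization of a smooth map with $F_a$ depending only on $x_a$ has $\gamma$ of order $M^{-1/2}$.

*Proof.* We may assume $\gamma\le1$. Put $\beta=\sqrt\gamma+M^{-1/2}$, and let $P_sg(x)=\mathbb E\,g(x+\sqrt s\,\xi)$. We have
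$$\partial_aP_sg=s^{-1/2}\,\mathbb E[g(x+\sqrt s\xi)\,\xi_a],\qquad\partial_a\partial_bP_sg=s^{-1}\,\mathbb E[g(x+\sqrt s\xi)(\xi_a\xi_b-\delta_{ab})].$$
So for $|g|\le1$, Bessel's inequality gives the pointwise bounds
$$\|\nabla P_sg\|\le s^{-1/2},\qquad\|\nabla^2P_sg\|\le\sqrt2/s. \tag{3}$$
We repeatedly use that, for every fixed $s$, the point $X+s\xi$ is uniform and independent of $\xi$.

**Step 1: a test field.** Let $\kappa=\lceil1/(\phi\sqrt M\beta)\rceil$ and $T=(\kappa\phi)^2$. Split the segment from $X$ to $X+\kappa\phi\xi$ into $\kappa$ equal parts. The triangle inequality gives
$$\int\|F-P_TF\|\le\kappa\phi M\gamma\le2\sqrt M\beta.$$
Define $g_a=(I-E_a)P_TF_a$. By Cauchy–Schwarz in $\mathbb R^M$,
$$\sum_a\int(F_a-E_aF_a)^2=\sum_a\int(F_a-E_aF_a)F_a\le\sum_a\int F_ag_a+2M\beta. \tag{4}$$

Let $h_a(x)$ be the integral of $g_a$ in the $a$-th variable from $0$ to $x_a$. Since $E_ag_a=0$, this is a smooth function on the torus. We have $\partial_ah_a=g_a$ and $|g_a|,|h_a|\le1$. By (3),
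$$\|\nabla h_a\|\le1+2T^{-1/2}\le3\sqrt M\beta.$$
Integrating along the segment from $X$ to $X'$ gives $\mathbb E(h_a(X)-h_a(X'))^2\le9\phi^2M\beta^2$. Hence the vector field $W=(h_aF_a)_{a\in[M]}$ satisfies
$$\|W\|\le\sqrt M,\qquad\mathbb E\|W(X)-W(X')\|\le\phi M\gamma+3\phi M\beta\le4\phi M\beta. \tag{5}$$

**Step 2: removing the locally constant region.** For each value $\sigma$ of $F$, let $p_\sigma=P_{\phi^2}\mathbf 1[F=\sigma]$. Fix a smooth function $\chi:[0,1]\to[0,1]$ that equals $0$ on $[0,0.6]$ and $1$ on $[0.9,1]$. Put $w=\sum_\sigma\chi(p_\sigma)$. At each point at most one $p_\sigma$ exceeds $1/2$. Thus $0\le w\le1$, and (3) gives
$$\|\nabla w\|\le C/\phi,\qquad\|\nabla^2w\|\le C/\phi^2. \tag{6}$$
If $w(x)<1$ then $\Pr[F(x+\phi\xi)\ne F(x)]\ge0.1$. Therefore $\int(1-w)\le10\tau$.

Let $O$ be the open set where some $p_\sigma$ exceeds $1/2$, and for $x\in O$ let $F^*(x)$ be that value $\sigma$. On $O$,
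$$\|F(x)-F^*(x)\|\le2\,\mathbb E\|F(x)-F(x+\phi\xi)\|.$$
The vector $(\partial_a(h_aw))_a$ vanishes outside $O$ and has norm at most $\sqrt M+C/\phi\le C/\phi$. Moreover,
$$\sum_a\int_OF^*_a\,\partial_a(h_aw)=\sum_\sigma\sum_a\sigma_a\int\partial_a\big(h_a\chi(p_\sigma)\big)=0.$$
It follows that
$$\Big|\sum_a\int F_a\,\partial_a(h_aw)\Big|\le2\phi M\gamma\cdot\frac C\phi\le CM\beta.$$
Expanding $\partial_a(h_aw)=g_aw+h_a\partial_aw$, we obtain
$$\sum_a\int F_ag_a\le10M\tau+CM\beta+\Big|\int\langle W,\nabla w\rangle\Big|. \tag{7}$$

**Step 3: the flux term.** Let $H=\sum_{i=0}^{\phi^{-2}-1}P_{i\phi^2}w$, so that
$$w=P_1w+(I-P_{\phi^2})H.$$
By (3) and (5), $|\int\langle W,\nabla P_1w\rangle|\le\sqrt M\le M\beta$. Since $(X,X')$ is exchangeable,
$$\int\langle W,\nabla(I-P_{\phi^2})H\rangle=\tfrac12\,\mathbb E\big\langle W(X')-W(X),\ \nabla H(X')-\nabla H(X)\big\rangle. \tag{8}$$

By (3) and (6), $\|\nabla^2H\|\le C\phi^{-2}\log M$ everywhere. Also,
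$$\nabla H(X')-\nabla H(X)=\phi\int_0^1\nabla^2H(X+s\phi\xi)\,\xi\,ds.$$
For a fixed matrix $A$ and $p\ge2$ we have $(\mathbb E\|A\xi\|^p)^{1/p}\le\sqrt p\,\|A\|$. Take $p=\log M$. Then the second vector in (8) has $L_p$ norm at most $C\phi^{-1}\log^{3/2}M$.

By (5), the norm of the first vector in the conjugate exponent is at most
$$(2\sqrt M)^{1/p}(4\phi M\beta)^{1-1/p}\le C\phi M\beta,$$
where we used $\phi M\beta\ge M^{-3/2}$. By Hölder's inequality, (8) is at most $CM\beta\log^{3/2}M$ in absolute value. Substituting into (7) and (4) proves the lemma. ∎

### 6.2 Distances in the Label Graph

**Lemma 6.2.** *W.h.p., any two states within $M$ hops in $Q$ have position vectors within Euclidean distance $(\log n)/M$ in $\mathbb T^M$.*

*Proof.* Let $K$ be the transition matrix of a random move. The expected number of edges of $Q$ between $q$ and $q'$ is at most $6\Delta K(q,q')$. So the expected number of simple paths with $i\le M$ edges whose endpoints violate the claim is at most $|\Omega|(6\Delta)^i$ times the probability that $i$ random moves from a uniform state do so.

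Given $\xi_a$, the increment $y=\lfloor U_a+\xi_a\rfloor$ has mean $\xi_a$ and lies in an interval of length $1$. Hoeffding's lemma gives $\mathbb Ee^{\lambda y}\le e^{\lambda^2}$ for all $\lambda$. Condition on which moves are slides. The total increments $Y_a$ are then independent, with $\mathbb Ee^{\lambda Y_a}\le e^{M\lambda^2}$, and hence $\mathbb Ee^{Y_a^2/(8M)}\le\sqrt2$. Thus
$$\Pr[\|Y\|>M\log n]\le2^{M/2}e^{-M\log^2n/8}.$$
The displacement is at most $\phi\|Y\|$, and $M|\Omega|(6\Delta)^M=e^{O(M\log n)}$. The claim follows. ∎

From now on assume (2) and the conclusion of Lemma 6.2. In particular, along a walk with at most $M$ edges, each position stays within $0.01$ of its initial value.

Fix a 5-Lipschitz function $\theta:\mathbb T\to[0,1]$ that equals $0$ within distance $0.1$ of $A_0$ and equals $1$ within distance $0.1$ of $A_1$. Let $e_1,e_2,e_3$ be the standard basis of $\mathbb R^3$. For a vertex $u$ of $\Gamma$, and a label $\sigma$ whose $a$-th position is $x_a$, define
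$$\Psi_a^u(\sigma)=\begin{cases}e_c&\text{if $u$ is the $a$-th tail of $\sigma$ and has color $c$ there},\\ \theta(x_a)\,e_c&\text{if $u$ is the $a$-th head of $\sigma$ and has color $c$ there},\\ 0&\text{otherwise}.\end{cases}$$
Two labels that are adjacent through a pivot have the same $\Psi_a^u$, because $\theta=0$ on $A_0$. The same holds for a reversal, because $\theta=1$ on $A_1$.

**Lemma 6.3.** *For all vertices $u_1,\dots,u_M$ of $\Gamma$ and all labels $\sigma,\sigma'$,*
$$\Big(\sum_a\|\Psi_a^{u_a}(\sigma)-\Psi_a^{u_a}(\sigma')\|^2\Big)^{1/2}\le\frac{5\log n}M\Big(\frac{\tilde d(\sigma,\sigma')}M+1\Big).$$

*Proof.* The claim is trivial if $\tilde d(\sigma,\sigma')=L$. Otherwise cut a shortest path into segments of $M$ edges and at most one shorter segment.

Consider one segment and one coordinate $a$. If the position visits $A_0\cup A_1$ during the segment, then $\theta$ is constant along it, and so is $\Psi_a^{u_a}$. Otherwise the coordinate is never pivoted or reversed. Then $\Psi_a^{u_a}$ changes by at most $5$ times the distance between the initial and final positions.

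By Lemma 6.2, each segment contributes at most $5(\log n)/M$ in Euclidean norm. ∎

### 6.3 From Labelings to Tables

A *table* is a map $F$ assigning to each state $q$ vectors $F_1(q),\dots,F_M(q)\in\Theta^3$, where $\Theta$ is the set of values of $\theta$ at multiples of $\phi$. A slide or pivot $qq'$ is *violated* if $F(q)\ne F(q')$. A reversal in coordinate $a$ is *violated* unless $F_a(q)$ and $F_a(q')$ are distinct standard basis vectors.

Each $g:\Omega\to\Sigma$ defines a table by $F_a(q)=\Psi_a^{u_a}(g(q))$, where $u_a$ is the $a$-th tail of $q$.

**Lemma 6.4.** *If $qq'\in E(Q)$, the state $q$ is not far, and $\tilde d(g(q),g(q'))\le M$, then $qq'$ is not violated.*

*Proof.* Let $((u,v),x)$ be the $a$-th coordinate of $q$. Follow a path of at most $M$ edges from $q$ to the state of $g(q)$, and then a shortest path of labels from $g(q)$ to $g(q')$. The $a$-th position stays within $0.02$ of $x$.

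If $x$ is farther than $0.02$ from $A_1$, this coordinate is never reversed. Then $u$ remains the tail, and both labels give it the same color.

Otherwise this coordinate is never pivoted, and $\theta=1$ throughout. Then the underlying edge remains $\{u,v\}$, and both labels color it in the same way.

In both cases $\Psi_a^u(g(q))=\Psi_a^u(g(q'))$, and this is a basis vector. Slides and pivots preserve all tails, so they are not violated. If $qq'$ is a reversal in coordinate $a$, we are in the second case, and $F_a(q')=\Psi_a^v(g(q'))$ is a different basis vector. ∎

**Lemma 6.5.** *W.h.p., for every table $F$, each of the functions*
$$\mathbf 1[qq'\text{ is violated}]\qquad\text{and}\qquad\mathbf 1[qq'\text{ is a slide}]\cdot\|F(q)-F(q')\|$$
*has average over $E(Q)$ within $M^{-2}$ of its expectation under $\mathcal D$.*

*Proof.* Both functions take values in $[0,\sqrt{3M}]$. For a fixed table, Hoeffding's inequality bounds each failure probability by $2\exp(-2\Delta|\Omega|/(3M^5))$. There are at most $M^{6M|\Omega|}$ tables, and $\Delta\ge M^{15}$. ∎

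### 6.4 Proof of Theorem 5.3

Assume (2) and the conclusions of Lemmas 6.2 and 6.5. Suppose that $g$ satisfies $\mathrm{far}(g)+\mathrm{len}(g)/M<\log^{-5}n$, and let $F$ be its table.

By Lemma 6.4, (2) and Markov's inequality, the fraction of violated edges of $Q$ is at most
$$12\,\mathrm{far}(g)+\mathrm{len}(g)/M=O(\log^{-5}n).$$
A slide that is not violated has $F(q)=F(q')$. Applying Lemma 6.3 to the violated slides shows that the second function in Lemma 6.5 has average $O(M^{-1}\log^{-4}n)$ over $E(Q)$.

By Lemma 6.5 the same bounds hold under $\mathcal D$. Removing the conditioning on $q\ne q'$ can only decrease them. So, starting from a uniform state,
$$\Pr[\text{a random move is violated}]=O(\log^{-5}n),\qquad\frac{\mathbb E_{\text{slide}}\|F(q)-F(q')\|}{\phi M}=O(\log^{-4}n). \tag{9}$$

Fix the $M$ directed edges and a color $c$. The $c$-th entries of $F_1,\dots,F_M$ define a map $\mathbb T^M\to[0,1]^M$, by rounding positions down to multiples of $\phi$. Under this rounding, the pair $(X,X')$ becomes exactly a random slide. Apply Lemma 6.1, average over the edges using the concavity of the square root, and sum over $c$. Since $\log M\le\log n$, we get
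$$\mathbb E\,\|F_a(q)-F_a(q^{(a)})\|^2=O(\log^{-1/2}n). \tag{10}$$
Here $a$ and $q$ are uniform, and $q^{(a)}$ is obtained from $q$ by resampling the $a$-th position.

We now define a random coloring of $\Gamma$. Choose $a$ uniformly, and choose all coordinates of a state other than the $a$-th uniformly. Write $\Phi(e,x)$ for the value of $F_a$ when the $a$-th coordinate is $(e,x)$. For each vertex $u$, choose a uniform neighbor $v_u$ and a uniform position $x_u\in A_0$. Color $u$ by the index of a largest entry of $\Phi((u,v_u),x_u)$.

Let $(u,v)$ be a uniform directed edge, and let $x\in A_1$ be a uniform position. Each of the two arcs contains a tenth of all positions. So by (9) and (10), the following hold with probability $1-o(1)$:

1. $\Phi((u,v),x)$ and $\Phi((v,u),x)$ are distinct basis vectors.
2. $\|\Phi((u,v),x)-\Phi((u,v),x_u)\|<1/2$, and likewise with $u$ and $v$ exchanged.
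3. $\Phi((u,v),x_u)=\Phi((u,v_u),x_u)$, and likewise with $u$ and $v$ exchanged.

A vector at distance less than $1/2$ from $e_c$ has its unique largest entry at index $c$. Hence, when these events hold, $u$ and $v$ receive different colors.

Some 3-coloring therefore leaves only an $o(1)$ fraction of the edges monochromatic. This contradicts the assumption that $\Gamma$ is a NO instance. ∎

## 7 Discussion and Future Research

**Randomness** enters in the choice of $Q$ and in the lifts. Explicit graphs with the same properties would allow ZPTIME to be replaced by DTIME in Theorem 1.1.

For 0-Extension, the **height of the tower** is what prevents a bound as sharp as Theorem 1.2, since each level multiplies the logarithm of the size by a constant. Our results do not decide whether the exact thresholds in terms of $N$ are $\log N/\log\log N$ for 0-Extension and $\log N$ for Metric Labeling.

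Finally, our instances have quasi-polynomial size. It remains open whether a factor of $\log^{1-\varepsilon}N$ is **NP-hard under polynomial-time reductions**.
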